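\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{nota}[equation]{Notation}
\newtheorem{ex}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\title{Local topological order and the spectral gap in two dimensions}
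\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that local topological order forces a spectral gap in translation invariant spin systems on $\bbZ^2$.
If a net of projections satisfies the first axiom of Jones, Naaijkens, Penneys, and Wallick, then its canonical state is a gapped ground state of a finite range Hamiltonian.
This answers a question of those authors in two dimensions, and no commutativity is assumed.
The same argument gives a converse to exponential clustering: every translation invariant pure state with rapidly decaying mutual information has a gapped almost local parent Hamiltonian.
It also shows that a translation invariant frustration free Hamiltonian is gapped whenever its local ground states are indistinguishable up to rapidly decaying errors in the completely bounded norm.
Finally, we show that the first statement fails for abstract nets of algebras.
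\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The rigorous theory of topological phases rests on two properties of a local Hamiltonian.
One is a spectral gap.
The other is \emph{local topological quantum order} (LTQO), which says that an observable well inside a region cannot distinguish the ground states of that region.
The stability theorems of \cite{BHM10,MZ13,NSY24} assume both, and in examples the two are established by unrelated methods.
For the AKLT model on the hexagonal lattice, for instance, LTQO comes from a polymer expansion \cite{JNY26}, and the gap from extensive numerical computations \cite{LSW20,PW20}.

Jones, Naaijkens, Penneys, and Wallick \cite{JNPW} developed a holographic description of topological order from indistinguishability alone.
Their input is a net of projections $p_\Lambda$, and their first axiom (LTO1) is an exact form of LTQO which singles out a canonical pure state.
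No Hamiltonian is involved, and they ask in \cite[\S5.3]{JNPW} whether this state is a ground state of a gapped local Hamiltonian.
This amounts to asking whether their axioms describe gapped matter.
The answer is clear for nets coming from commuting projector models, but (LTO1) does not require the projections to commute.
Our first theorem answers the question for two dimensional spin systems.
We write $\Lambda_N$ for a square of side $N$, and `gap' always refers to the bulk gap in the GNS representation (Definition~\ref{defn:Gap}).

\begin{thmalpha}\label{thm:A}
Let $(p_\Lambda)$ be a translation invariant net of projections in a quantum spin system on $\bbZ^2$ which satisfies {\rm (LTO1)}.
For all large $N$, the canonical state is the only zero energy state of the finite range Hamiltonian $\sum_{v\in\bbZ^2}(1-p_{\Lambda_N+v})$, and this Hamiltonian has gap at least $(1-o(1))N^2$.
\end{thmalpha}

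The axioms of \cite{JNPW} make sense for nets of algebras which are not tensor products.
In that generality the answer is negative, even when all four axioms hold (Example~\ref{ex:Gapless}).

Behind Theorem~\ref{thm:A} is a more general problem: how can one recognize a gapped ground state from the state itself?
A gap implies exponential decay of correlations \cite{HK06,NS06}.
On a chain there are results in the opposite direction, such as the gapped parent Hamiltonians of \cite{FNW92} and the area law of \cite{BH15}.
We prove a converse in the plane, with correlations measured by the mutual information.

\begin{thmalpha}\label{thm:B}
Let $\omega$ be a translation invariant pure state of a quantum spin system on $\bbZ^2$.
Suppose there are a constant $m$ and a function $F$ decaying faster than any power such that
\[
I(X:W)\leq |X|^m\,F(\dist(X,W))
\]
for all rectangles $X$ and all finite sets $W$ disjoint from $X$.
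Then $\omega$ is the only zero energy state of a gapped, translation invariant, frustration free Hamiltonian whose terms have tails decaying faster than any power.
\end{thmalpha}

Decay of this kind is known to pass from one state to every state in the same gapped phase, and it is argued in \cite{YLLLZ25} that it holds in chiral phases as well.
To our knowledge, the closest earlier result is that of Kim, Lin, Ranard, and Shi \cite{KLRS24}, who construct a commuting parent Hamiltonian for states satisfying both entanglement bootstrap axioms A0 and A1 of \cite{SKK20} exactly.
Axiom A1 is a Markov condition.
It can be destroyed by a finite depth circuit \cite{WDC19}, and its exact form excludes chiral states \cite{KLRS24}.
The hypothesis of Theorem~\ref{thm:B} is an approximate form of A0 at all scales, and we assume nothing in place of A1.
A related class of states is studied in \cite{KKR26}, where its defining conditions are derived from a variant of LTQO for commuting Hamiltonians.

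The method also applies to a given Hamiltonian.
We say LTQO is \emph{complete} if its error bounds remain valid for observables that also act on an ancilla (Definition~\ref{defn:LTQO}).
Exact LTQO is always complete.

\begin{thmalpha}\label{thm:C}
A translation invariant, finite range, frustration free Hamiltonian on $\bbZ^2$ which satisfies complete LTQO is gapped.
Ordinary LTQO suffices if the ground state satisfies the hypothesis of Theorem~\ref{thm:B}.
\end{thmalpha}

The martingale method \cite{Nac96,KL18} and the boundary state criterion for tensor networks \cite{KLP19} need control of the ground spaces up to the edge of a region.
Theorem~\ref{thm:C} needs it only in the interior.
In this respect it is a quantum counterpart of the theorem of Martinelli, Olivieri, and Schonmann \cite{MOS94} that weak mixing implies strong mixing for planar classical systems; see also \cite{Ott25} and Example~\ref{ex:Markov}.

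The proof compares the projection detecting an excitation in a rectangle with those for its two halves.
We first show that the entropy of an $n\times h$ rectangle is $\alpha n+\beta h-\gamma+o(1)$.
This has two consequences: the state is nearly Markov along a row of rectangles, and A1 fails by at most $2\gamma+o(1)$.
A bounded failure turns out to be enough to prevent an excitation from hiding from both halves.
We then improve this qualitative statement to an operator inequality with constant $1$, which can be iterated over all scales.

We use translation invariance and two dimensionality in an essential way, and we make no claim about edge spectra.
We also do not know whether ordinary LTQO with non-zero errors implies decay of the mutual information.

In \S\ref{sec:Nets}, we fix definitions and attach a family of projections to each clustering state.
The entropy formula is proved in \S\ref{sec:Entropy}, and the operator inequality in \S\ref{sec:Merging}.
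We deduce Theorems~\ref{thm:A}--\ref{thm:C} in \S\ref{sec:Gap}, and \S\ref{sec:Examples} contains two examples.

\section{Clustering states and nets of projections}\label{sec:Nets}

\subsection{Spin systems and parent Hamiltonians}

Let $\fA$ be the quasi-local algebra on $\bbZ^2$ with a copy of $\bbC^d$ at each site, and let $\fA(X)$ be the algebra of a finite set $X$.
For a rectangle $X$, we write $\ell(X)$ for its longer side and $X^{+t}$ for the rectangle obtained by adding $t$ rows or columns on each of its four sides.
We set $\Lambda_n:=[-\lfloor n/2\rfloor,n-\lfloor n/2\rfloor)^2\cap\bbZ^2$.
A quantity is $O(N^{-\infty})$ if it is $O(N^{-k})$ for every $k$.

Throughout, $\omega$ is a translation invariant state with GNS vector $\Omega$ and density matrices $\rho_X$.
We put $\Var(x):=\omega(x^*x)-|\omega(x)|^2$.
Entropies $S(X)$, conditional entropies $S(X|Y):=S(X\cup Y)-S(Y)$, and mutual informations refer to $\omega$ unless a subscript indicates another state.
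Logarithms are natural.
We freely use strong subadditivity (SSA), weak monotonicity $S(X|Y)+S(X|Z)\geq0$ for disjoint $X,Y,Z$, and the continuity bounds for entropy and conditional entropy in \cite{Win16}.

\begin{defn}\label{defn:Gap}
Let $h_0\in\fA$ be positive with $\omega(h_0)=0$ and $\dist(h_0,\fA(\Lambda_n))=O(n^{-\infty})$, and let $h_v$ be its translates.
We call $H=\sum_v h_v$ a \emph{frustration free Hamiltonian} for $\omega$.
It has \emph{finite range} if $h_0$ is local.
A \emph{zero energy state} is a state vanishing on every $h_v$.
We say $H$ has \emph{gap at least} $\lambda>0$ if
\begin{equation}\label{eq:Gap}
\sum_{v\in\bbZ^2}\omega(x^*h_vx)\geq\lambda\Var(x)
\qquad\text{for all local }x.
\end{equation}
\end{defn}

The left side of \eqref{eq:Gap} is the expectation of the GNS Hamiltonian in $x\Omega$.
So this is the usual bulk gap \cite{NSY24}: the kernel of the GNS Hamiltonian is $\bbC\Omega$, and the rest of its spectrum lies in $[\lambda,\infty)$.

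\subsection{Entropic clustering and local topological order}

Call a non-negative function $\varepsilon(X,t)$ of a rectangle and an integer \emph{negligible} if for every $\theta>0$,
\[
\sup\{\varepsilon(X,t)\mid \ell(X)\leq N,\ t\geq N^\theta\}=O(N^{-\infty}).
\]

\begin{defn}
We say $\omega$ is \emph{entropically clustering} if the following function is negligible:
\begin{equation}\label{eq:delta}
\delta(X,t):=S(X)+S(X^{+t})-S(X^{+t}\setminus X).
\end{equation}
\end{defn}

If a system $E$ purifies $\rho_{X^{+t}}$, then $\delta(X,t)=I(X:E)$.
Any finite set $W$ disjoint from $X^{+t}$ can be made part of such an $E$, so
\begin{equation}\label{eq:MI}
I(X:W)\leq\delta(X,t)\qquad\text{whenever }W\cap X^{+t}=\emptyset.
\end{equation}

\begin{rem}\label{rem:Pure}
If $\omega$ is pure, then $\delta(X,t)$ is the supremum of the left side of \eqref{eq:MI} over $W$.
Indeed, the GNS space factors as $\mathcal H_{X^{+t}}\otimes\mathcal H_E$, where the observables outside $X^{+t}$ generate $B(\mathcal H_E)$, and relative entropy converges along increasing subalgebras \cite[Ch.~5]{OP93}.
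Hence the states in Theorem~\ref{thm:B} are entropically clustering.
\end{rem}

\begin{defn}\label{defn:LTQO}
Let $p_Y\in\fA(Y)$ be a translation invariant family of projections, indexed by rectangles, with $\omega(p_Y)=1$.
For $Y=X^{+t}$, define
\[
\Theta_{X,t}:\fA(X)\to\fA(Y),\qquad \Theta_{X,t}(x):=p_Yxp_Y-\omega(x)p_Y.
\]
The family satisfies \emph{LTQO} if $\|\Theta_{X,t}\|$ is negligible, and \emph{complete LTQO} if the completely bounded norm $\|\Theta_{X,t}\|_{\rm cb}$ is negligible.
For a finite range frustration free Hamiltonian, these terms refer to the projections $p_Y$ onto the kernel of the sum of the terms supported in $Y$.
\end{defn}

\begin{ex}\label{ex:LTO1}
A net of projections in the sense of \cite{JNPW} is a family of non-zero projections $p_Y\in\fA(Y)$ which decreases as $Y$ grows.
Axiom (LTO1) gives $p_{X^{+t}}\fA(X)p_{X^{+t}}=\bbC p_{X^{+t}}$ once $t$ exceeds a fixed constant.
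The scalars obtained in this way define the canonical state $\omega$, and $\omega(p_Y)=1$ for all $Y$ \cite[\S2.3]{JNPW}.
Thus $\Theta_{X,t}=0$ for large $t$, and complete LTQO holds.
\end{ex}

\begin{lem}\label{lem:LTQOClusters}
If some family $(p_Y)$ satisfies complete LTQO, then $\omega$ is entropically clustering.
\end{lem}
\begin{proof}
Let $Y=X^{+t}$, and let $\Phi\in\mathcal H_Y\otimes\mathcal H_E$ purify $\rho_Y$.
Then $p_Y\Phi=\Phi$.
For $x\in\fA(X)\otimes B(\mathcal H_E)$, it follows that
\[
\Tr\big((\rho_{XE}-\rho_X\otimes\rho_E)x\big)=\langle\Phi,(\Theta_{X,t}\otimes{\rm id})(x)\Phi\rangle .
\]
So $\|\rho_{XE}-\rho_X\otimes\rho_E\|_1\leq\varepsilon:=\|\Theta_{X,t}\|_{\rm cb}$.
Continuity of $S(X|E)$ gives $\delta(X,t)=O(\varepsilon|X|+\sqrt\varepsilon)$.
\end{proof}

\subsection{Asymptotic nets of projections}

A clustering state may have local density matrices of full rank, and then no local projection other than $1$ fixes $\Omega$.
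We therefore allow projections with tails.

\begin{defn}\label{defn:AsymptoticNet}
An \emph{asymptotic net} for $\omega$ is a translation invariant family of projections $P_Y\in\fA$, indexed by rectangles, such that for some non-increasing $f(n)=O(n^{-\infty})$:
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $\omega(P_Y)=1$,
\item\label{P2} $\dist(P_Y,\fA(Y^{+t}))\leq f(\ell(Y)+t)$ for all $t\geq0$, and
\item\label{P3} $\|P_YxP_Y-\omega(x)P_Y\|\leq f(\ell(Y))\|x\|$ whenever $x\in\fA(Z)$ and $Z^{+t}\subset Y$ with $t\geq\ell(Y)^{1/10}$.
\end{enumerate}
We write $Q_Y:=1-P_Y$.
\end{defn}

Every family satisfying LTQO is an asymptotic net.
Applying the trace preserving conditional expectation, we may take the approximants in \ref{P2} to be positive contractions, at the cost of a factor $2$.

The next lemma is the familiar passage from decoupling to local correctability, compare \cite{FHKK17}.

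\begin{lem}\label{lem:Test}
Let $Y=X^{+t}$ and $\varepsilon=\delta(X,t)$.
There is a projection $p\in\fA(Y)$ with $\omega(1-p)\leq\varepsilon^{1/2}$ and $\|pxp-\omega(x)p\|\leq4\varepsilon^{1/4}\|x\|$ for all $x\in\fA(X)$.
\end{lem}
\begin{proof}
Let $\Phi$ purify $\rho_Y$ on $YE$.
Since $I(X:E)=\varepsilon$, the squared fidelity of $\rho_{XE}$ and $\rho_X\otimes\rho_E$ is at least $e^{-\varepsilon}\geq1-\varepsilon$.
Choose purifications $\varphi$ of $\rho_X$ on $XK$ and $\varphi'$ of $\rho_E$ on $K'E$, with $K,K'$ large enough.
By Uhlmann's theorem, there is an isometry $V$ from $Y\setminus X$ to $KK'$ such that $|\langle\varphi\otimes\varphi',V\Phi\rangle|^2\geq1-\varepsilon$.
The positive contraction $y:=V^*(|\varphi\rangle\langle\varphi|\otimes1_{K'})V\in\fA(Y)$ then satisfies $\omega(1-y)\leq\varepsilon$.

Let $p$ be the spectral projection of $y$ for $[1-\varepsilon^{1/2},1]$.
Then $\omega(1-p)\leq\varepsilon^{1/2}$.
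If $\xi$ is a unit vector in the range of $p$, the marginal of $V\xi$ on $XK$ is within $2\varepsilon^{1/4}$ of $|\varphi\rangle\langle\varphi|$ in trace norm.
As $V$ does not act on $X$, we get $|\langle\xi,x\xi\rangle-\omega(x)|\leq2\varepsilon^{1/4}\|x\|$.
The norm of an operator is at most twice its numerical radius, which finishes the proof.
\end{proof}

\begin{prop}\label{prop:NetExists}
Every entropically clustering state has an asymptotic net.
\end{prop}
\begin{proof}
It suffices to treat one rectangle $Y$ in each translation class.
Put $\ell=\ell(Y)$ and $t_0=\lceil\ell^{1/10}\rceil$.
If $Y$ is not of the form $X^{+t_0}$, then \ref{P3} is vacuous and we set $P_Y=1$.
Otherwise let $p_0\in\fA(Y)$ be given by Lemma~\ref{lem:Test} for $(X,t_0)$.
We correct $p_0$ successively on the rectangles $Y_j:=Y^{+(2^j-1)\ell}$.
Let $q_j\in\fA(Y_{j+1})$ be given by Lemma~\ref{lem:Test} for $(Y_j,2^j\ell)$.

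Given a projection $p_j\in\fA(Y_j)$, set
\[
\varepsilon_j:=\|(1-p_j)q_j\|,\qquad y_j:=q_j+(1-q_j)p_j(1-q_j).
\]
Comparing blocks with respect to $q_j$ gives $\|y_j-p_j\|\leq3\varepsilon_j$, so the spectrum of $y_j$ lies within $3\varepsilon_j$ of $\{0,1\}$.
Let $p_{j+1}\in\fA(Y_{j+1})$ be the spectral projection of $y_j$ for $(1/2,1]$.
Then $p_{j+1}\geq q_j$ and $\|p_{j+1}-p_j\|\leq6\varepsilon_j$.

Since $p_{j+1}\geq q_j$, we have $\omega(1-p_j)=O((2^j\ell)^{-\infty})$ for every $j\geq0$.
Hence
\[
\varepsilon_j^2=\|q_j(1-p_j)q_j\|\leq\omega(1-p_j)+4\delta(Y_j,2^j\ell)^{1/4}=O((2^j\ell)^{-\infty}).
\]
So $p_j$ converges in norm to a projection $P_Y$ with $\omega(P_Y)=1$ and $\|P_Y-p_j\|=O((2^j\ell)^{-\infty})$.
This gives \ref{P1} and \ref{P2}, and \ref{P3} is inherited from $p_0$.
\end{proof}

From here until the end of \S\ref{sec:Iteration}, $\omega$ is entropically clustering and $(P_Y)$ is an arbitrary asymptotic net for it.

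\section{The entropy of a rectangle}\label{sec:Entropy}

Write $S(n,h)$ for the entropy of a rectangle of width $n$ and height $h$.
By SSA and translation invariance, $S(n,h)$ is concave in each variable, and it vanishes when either variable does.
Hence $S(n,h)/n$ decreases to a limit $\alpha(h)$.
A non-negative concave function on the non-negative integers is non-decreasing.
This applies to $h\mapsto\alpha(h)$ and to $n\mapsto S(n,h)-n\alpha(h)$.

\begin{lem}\label{lem:Strips}
For $0<\theta<1$ and $n\geq h$, we have $0\leq S(n,h)-n\alpha(h)\leq C_\theta\,hn^\theta$.
Moreover, $\alpha(h)$ increases to a finite limit $\alpha$, and $\alpha-\alpha(h)=O(h^{-\infty})$.
\end{lem}
\begin{proof}
The quantity $2S(n,h)-S(2n,h)$ is the mutual information of two adjacent $n\times h$ rectangles.
Deleting from the second rectangle the $\lceil n^\theta\rceil$ columns nearest to the first lowers it by at most $2h\lceil n^\theta\rceil\log d$.
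By \eqref{eq:MI}, what remains is $O(1)$.
Therefore
\[
\frac{S(n,h)}{n}-\alpha(h)=\sum_{j\geq0}\frac{2S(2^jn,h)-S(2^{j+1}n,h)}{2^{j+1}n}=O(hn^{\theta-1}).
\]

Next fix an integer $p\geq2$, and let $X$ be an $n\times h$ rectangle with $n=h^p$.
The set $X^{+h}\setminus X$ consists of two translates of $X$ and $6h^2$ further sites.
As $\delta(X,h)=O(1)$, subadditivity gives
\[
S(n,h)+S(n+2h,3h)\leq2S(n,h)+O(h^2).
\]
By the first part with $\theta=1/2$, we get $n\alpha(3h)\leq n\alpha(h)+O(hn^{1/2}+h^2)$.
Since $p$ is arbitrary, $\alpha(3h)-\alpha(h)=O(h^{-\infty})$.
Now sum over the heights $3^jh$.
\end{proof}

Define $\beta$ in the same way with the two coordinates exchanged.

\begin{thm}\label{thm:Entropy}
There is a constant $\gamma\geq0$ such that for every $\theta>0$,
\[
S(n,h)=\alpha n+\beta h-\gamma+o(1)
\]
as $N\to\infty$, uniformly for $N^\theta\leq n,h\leq N$.
\end{thm}
\begin{proof}
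Put $g(n,h):=S(n,h)-\alpha n-\beta h$ and $a(n):=g(n,n)$.
Since $S(n,h)-n\alpha(h)$ is non-decreasing in $n$, Lemma~\ref{lem:Strips} and its vertical analogue give
\begin{equation}\label{eq:Monotone}
g(n,h)\leq g(n',h')+O(N^{-\infty})
\qquad\text{for }N^\theta\leq n\leq n'\leq N,\quad N^\theta\leq h\leq h'\leq N.
\end{equation}
Applying this along a chain of doublings, we obtain $a(n)\leq a(n')+O(n^{-\infty})$ for all $n'\geq n$.
So $a(n)$ has a limit in $(-\infty,\infty]$.
By \eqref{eq:Monotone}, $g(n,h)$ lies between $a(\min(n,h))$ and $a(\max(n,h))$ up to $O(N^{-\infty})$.
It thus suffices to show that $\lim a(n)\leq0$.

We begin with a rough bound.
Let $X$ be an $n\times n$ square and $t=\lceil n^{1/5}\rceil$.
Cutting $X^{+t}\setminus X$ into four bars and four corners, and using Lemma~\ref{lem:Strips} with $\theta=1/5$, we find
\[
S(n,n)+S(n+2t,n+2t)\leq2S(n,t)+2S(t,n)+O(t^2)\leq2(\alpha+\beta)n+O(n^{2/5}).
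\]
Together with \eqref{eq:Monotone}, this gives $a(n)\leq O(n^{2/5})$.

Now take $t=n$.
Write $X^{+n}\setminus X=U\cup V$, where $U$ is the union of the two horizontal $3n\times n$ bars and $V$ is the union of the two vertical ones.
The set $U\cap V$ consists of four $n\times n$ squares separated by gaps of width $n$.
By \eqref{eq:delta} and \eqref{eq:MI}, up to errors $O(n^{-\infty})$,
\[
S(U\cup V)=S(n,n)+S(3n,3n),\qquad S(U\cap V)=4S(n,n).
\]
So SSA gives
\[
5S(n,n)+S(3n,3n)\leq2S(3n,n)+2S(n,3n)+O(n^{-\infty}).
\]
The linear terms equal $8(\alpha+\beta)n$ on both sides.
After cancelling them and applying \eqref{eq:Monotone} on the right, we get $5a(n)+a(3n)\leq4a(3n)+O(n^{-\infty})$.
Iterating,
\[
a(n)\leq(3/5)^j\,a(3^jn)+O(n^{-\infty})\qquad\text{uniformly in }j.
\]
Since $3^{2/5}<5/3$, the rough bound lets us send $j\to\infty$.
We conclude that $a(n)\leq O(n^{-\infty})$.
\end{proof}

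\section{Merging two rectangles}\label{sec:Merging}

\begin{nota}
Fix $c\geq1$, let $N$ be large, and put $t:=\lceil N^{1/8}\rceil$.
A \emph{split rectangle} is a rectangle $X=A\sqcup B$, cut by a line into two rectangles whose sides all lie in $[N/c,cN]$.
By symmetry, we assume in proofs that $A$ is to the left of $B$.
The statements below hold for all sufficiently large $N$, depending on $c$, and their error terms are uniform over split rectangles.
We write $x\approx y$ if $\|x-y\|=O(N^{-\infty})$, and $x\lesssim y$ if $x\leq y+O(N^{-\infty})1$.
Operator inequalities are checked on vectors in a faithful representation of $\fA$.
\end{nota}

For rectangles $Y,Z$ with sides comparable to $N$, Definition~\ref{defn:AsymptoticNet} has the following consequences.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} If $Z^{+t}\subset Y$, then $Q_ZP_Y\approx0$.
Hence $Q_YQ_ZQ_Y\approx Q_Z$ and $Q_Z\lesssim Q_Y$.
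\item\label{F2} If $Y\cap Z=\emptyset$, then $P_YP_Z\approx P_ZP_Y$.
\item\label{F3} If $Z^{+t}\subset Y$ and $\sigma$ is a state with $\sigma(P_Y)=1$, then $\|\sigma_Z-\rho_Z\|_1=O(N^{-\infty})$.
\end{enumerate}
To see \ref{F1}, approximate $Q_Z$ by an element of $\fA(Z)$ and apply \ref{P3} and \ref{P1} to $P_YQ_ZP_Y$.
The other two are immediate from \ref{P2} and \ref{P3} respectively.

\subsection{A recovery channel}

Let $D$ denote relative entropy.
The measured relative entropy $D_{\rm M}(\sigma\|\tau)$ is the supremum, over all measurements, of the relative entropy of the two outcome distributions.
It satisfies Pinsker's inequality $\|\sigma-\tau\|_1^2\leq2D_{\rm M}(\sigma\|\tau)$.
A two outcome measurement also shows that
\begin{equation}\label{eq:Binary}
\Tr(\sigma q)\log\frac{1}{\Tr(\tau q)}\leq D_{\rm M}(\sigma\|\tau)+\log2
\qquad\text{for }0\leq q\leq1.
\end{equation}
We need the following theorem of Sutter, Berta, and Tomamichel.

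\begin{thm*}[{\cite[\S4]{SBT17}}]
Let $\tau$ be a positive definite matrix and $\mathcal N$ a quantum channel such that $\mathcal N(\tau)$ is positive definite.
There is a channel $\cR$, depending only on $\tau$ and $\mathcal N$, such that every density matrix $\sigma$ satisfies
\[
D_{\rm M}(\sigma\|\cR\mathcal N\sigma)\leq D(\sigma\|\tau)-D(\mathcal N\sigma\|\mathcal N\tau).
\]
\end{thm*}

The next lemma provides a single channel which nearly recovers $\omega$, and which recovers up to a bounded relative entropy every state that looks like $\omega$ near $B$.
The use of weak monotonicity to obtain such a bound from local data comes from \cite{Kim14,SKK20}.

\begin{lem}\label{lem:Recovery}
For each split rectangle $X=A\sqcup B$, there is a channel $\cR$ from $A$ to $X$ such that
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\|\cR(\rho_A)-\rho_X\|_1=o(1)$, and
\item $D_{\rm M}(\sigma_X\|\cR(\sigma_A))\leq2\gamma+o(1)$ for every state $\sigma$ with $\|\sigma_{B^{+t}}-\rho_{B^{+t}}\|_1\leq N^{-3}$.
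\end{enumerate}
\end{lem}
\begin{proof}
Say $B$ has width $n$ and height $h$.
Let $M:=A\cap B^{+t}$, which is a $t\times h$ rectangle, and let $G:=B^{+t}\setminus X$.
Thus $M$ and $G$ partition the collar $B^{+t}\setminus B$.
By Theorem~\ref{thm:Entropy},
\begin{equation}\label{eq:Markov}
S(B|M)=\alpha n+o(1),\qquad S(B|A)=\alpha n+o(1).
\end{equation}

We next bound $S(B|G)$.
Let $V$ consist of the leftmost $t$ columns of $B^{+t}$.
Then $G\cup V$ is the whole collar, and $G\cap V$ consists of two $t\times t$ squares separated by $h$ rows.
By SSA, \eqref{eq:delta}, \eqref{eq:MI}, and Theorem~\ref{thm:Entropy},
\begin{align*}
S(G)&\geq S(G\cup V)+S(G\cap V)-S(V)\\
&=S(n,h)+S(n+2t,h+2t)+2S(t,t)-S(t,h+2t)+o(1)\\
&=\alpha(2n+3t)+\beta(h+2t)-3\gamma+o(1).
\end{align*}
The set $B\cup G$ is the union of the rectangle $B^{+t}\setminus V$ with the top $t$ rows and the bottom $t$ rows of $B^{+t}$.
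Two applications of SSA give
\begin{align*}
S(B\cup G)&\leq S(n+t,h+2t)+2\big(S(n+2t,t)-S(n+t,t)\big)\\
&=\alpha(n+3t)+\beta(h+2t)-\gamma+o(1).
\end{align*}
Subtracting and using \eqref{eq:Markov}, we obtain
\begin{equation}\label{eq:BoundedA1}
S(B|M)+S(B|G)\leq2\gamma+o(1).
\end{equation}

Let $\tau$ be the mixture of $\rho_{M\cup B}$ and the maximally mixed state on $M\cup B$, the latter with weight $N^{-3}$.
Both $\|\log\tau\|$ and $\|\log\tau_M\|$ are $O(N^2)$.
Let $\cR$ be the recovery channel for $1_{A\setminus M}\otimes\tau$ and the partial trace over $B$.
For $\sigma$ as in (2), we get
\begin{align*}
D_{\rm M}(\sigma_X\|\cR(\sigma_A))
&\leq-S(B|A)_\sigma+\Tr(\sigma_M\log\tau_M)-\Tr(\sigma_{M\cup B}\log\tau)\\
&=-S(B|A)_\sigma+S(B|M)+o(1).
\end{align*}
In the second line we used $\|\sigma_{M\cup B}-\tau\|_1=O(N^{-3})$ and continuity of entropy.

For $\sigma=\omega$, the right side is $o(1)$ by \eqref{eq:Markov}, and (1) follows from Pinsker's inequality.
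For general $\sigma$, weak monotonicity gives $-S(B|A)_\sigma\leq S(B|G)_\sigma$.
As $B\cup G\subset B^{+t}$, we have $S(B|G)_\sigma=S(B|G)+o(1)$.
So (2) follows from \eqref{eq:BoundedA1}.
\end{proof}

\begin{lem}\label{lem:Weak}
There is a constant $K$, depending only on $\gamma$, such that every split rectangle satisfies
\[
Q_X\leq K\big(Q_{A^{+2t}}+Q_{B^{+2t}}\big)+\tfrac12.
\]
\end{lem}
\begin{proof}
Choose $0<\varepsilon<1/9$ so that $\log(1/(9\varepsilon))\geq16(2\gamma+1)$, and put $K:=\varepsilon^{-2}$.
It suffices to test the inequality on unit vectors $\psi$ with $\|Q_{A^{+2t}}\psi\|\leq\varepsilon$ and $\|Q_{B^{+2t}}\psi\|\leq\varepsilon$.
Let $\varphi_A$ and $\varphi_B$ be the normalizations of $P_{A^{+2t}}\psi$ and $P_{B^{+2t}}\psi$.
Each lies within $2\varepsilon$ of $\psi$.

Let $\sigma$ be the vector state of $\varphi_B$.
By \ref{F3}, Lemma~\ref{lem:Recovery}(2) applies to $\sigma$.
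By \ref{F3} for $\varphi_A$, we also have
\[
\|\sigma_A-\rho_A\|_1\leq2\|\varphi_A-\varphi_B\|+o(1)\leq8\varepsilon+o(1).
\]
Pick $q\in\fA(X)$ with $0\leq q\leq1$ and $q\approx Q_X$.
Then $\omega(q)=o(1)$, so Lemma~\ref{lem:Recovery}(1) gives $\Tr(\cR(\sigma_A)q)\leq9\varepsilon$ for large $N$.
By \eqref{eq:Binary},
\[
\sigma(q)\log\frac1{9\varepsilon}\leq2\gamma+\log2+o(1).
\]
Hence $\sigma(Q_X)\leq1/16$ for large $N$, and $\|Q_X\psi\|\leq1/4+2\varepsilon<1/2$.
\end{proof}

\subsection{Approximate subadditivity}

We first remove the additive constant from Lemma~\ref{lem:Weak}, and then replace $K$ by $1$.
Each step costs a slight enlargement of $A$ and $B$.

\begin{lem}\label{lem:Homogeneous}
With $u:=3t^2$, every split rectangle satisfies $Q_X\lesssim2K\big(Q_{A^{+u}}+Q_{B^{+u}}\big)$.
\end{lem}
\begin{proof}
For $0\leq j\leq t$, cut $X_j:=X^{+3jt}$ into $A_j\sqcup B_j$ along the line that separates $A$ from $B$.
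These are split rectangles for the constant $2c$.
For $j<t$, apply Lemma~\ref{lem:Weak} to $X_j$ and multiply by $Q_{X_{j+1}}$ on both sides.
Two uses of \ref{F1} give
\[
Q_{X_j}\lesssim K\big(Q_{A_j^{+2t}}+Q_{B_j^{+2t}}\big)+\tfrac12Q_{X_{j+1}}
\lesssim K\big(Q_{A^{+u}}+Q_{B^{+u}}\big)+\tfrac12Q_{X_{j+1}}.
\]
Iterating from $j=0$ to $j=t-1$ leaves a remainder of norm at most $2^{-t}=O(N^{-\infty})$.
\end{proof}

\begin{prop}\label{prop:Subadditive}
With $T:=\lfloor N^{3/4}\rfloor$, every split rectangle satisfies
\[
Q_X\leq Q_{A^{+T}}+Q_{B^{+T}}+O(N^{-1/8}).
\]
\end{prop}
\begin{proof}
Put $J:=\lfloor N^{1/4}\rfloor$ and $R_j:=P_{A^{+4ju}}$ for $1\leq j\leq J+1$.
Note that $Ju=O(N^{1/2})$ is much smaller than $T$.
Let $\psi$ be a unit vector and $\varphi:=P_{B^{+T}}\psi$.
By \ref{F1}, $R_jR_{j+1}\approx R_{j+1}$, so
\[
\|R_j\varphi-R_{j+1}\varphi\|^2\approx\|R_j\varphi\|^2-\|R_{j+1}\varphi\|^2.
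\]
The right side telescopes, so there is a $j\leq J$ for which the left side is at most $2/J$.
Set $\chi:=R_j\varphi$.

We show that $\chi$ has almost no excitations in $X$.
Move the line that separates $A$ from $B$ to the right by $(4j+2)u$.
This gives a new split rectangle $X=A'\sqcup B'$, for the constant $2c$.
Since $(A')^{+(u+t)}\subset A^{+4(j+1)u}$, \ref{F1} gives
\[
\|Q_{(A')^{+u}}\chi\|\leq\|Q_{(A')^{+u}}R_{j+1}\varphi\|+\sqrt{2/J}=O(N^{-1/8}).
\]
The rectangle $(B')^{+u}$ is disjoint from $A^{+4ju}$, and $(B')^{+(u+t)}\subset B^{+T}$.
So \ref{F2} and \ref{F1} give
\[
Q_{(B')^{+u}}\chi\approx R_jQ_{(B')^{+u}}P_{B^{+T}}\psi\approx0.
\]
Lemma~\ref{lem:Homogeneous} for $A'\sqcup B'$ now shows that $\|Q_X\chi\|=O(N^{-1/8})$.

Finally, $\psi-\chi$ is the sum of the orthogonal vectors $(1-R_j)\psi$ and $R_jQ_{B^{+T}}\psi$, and $1-R_j\lesssim Q_{A^{+T}}$.
Therefore
\[
\|Q_X\psi\|^2\leq\|\psi-\chi\|^2+O(N^{-1/8})\leq\|Q_{A^{+T}}\psi\|^2+\|Q_{B^{+T}}\psi\|^2+O(N^{-1/8}).
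\qedhere
\]
\end{proof}

\begin{cor}\label{cor:Four}
Let $N':=2N-12T$.
There are four translates $Z_1,\dots,Z_4$ of $\Lambda_N$, contained in $\Lambda_{N'}^{+3T}$, such that
\[
Q_{\Lambda_{N'}}\leq\sum_{k=1}^4Q_{Z_k}+O(N^{-1/8}).
\]
\end{cor}
\begin{proof}
Divide $\Lambda_{N'}$ into four squares $W_k$ of side $N-6T$, and put $Z_k:=W_k^{+3T}$.
Apply Proposition~\ref{prop:Subadditive} to the vertical midline, and then to the horizontal midline of each of the two resulting rectangles.
The four rectangles so obtained lie in the squares $W_k^{+2T}$, and \ref{F1} completes the proof.
\end{proof}

\section{The spectral gap}\label{sec:Gap}

\subsection{Iteration over scales}\label{sec:Iteration}

We now iterate Corollary~\ref{cor:Four}, in the spirit of the divide and conquer method \cite{KL18}.
Its additive error cannot be summed over the lattice, so we first convert it into terms that detect excitations at larger scales.
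A similar decomposition appears in \cite{MZ13}.

Fix a large $N_0$ and put $N_{j+1}:=2N_j-12\lfloor N_j^{3/4}\rfloor$, so that $1.9N_j\leq N_{j+1}\leq2N_j$.
Write $P_j:=P_{\Lambda_{N_j}}$ and $Q_j:=1-P_j$.
Constants denoted by $C$ are independent of $N_0$ and $j$.

\begin{lem}\label{lem:Tails}
Let $Z$ be one of the five squares in Corollary~\ref{cor:Four} for $N=N_j$.
Every vector $\psi$ in every representation of $\fA$ satisfies
\[
\|Q_ZP_{j+2}\psi\|\leq C\sum_{i\geq j+3}N_i^{-2}\|Q_i\psi\|.
\]
\end{lem}
\begin{proof}
Put $D_{j+1}:=Q_Z$, and $D_i:=D_{i-1}P_i$ for $i\geq j+2$.
By \ref{P1}, each $D_i$ annihilates $\Omega$.
For $i\geq j+2$, the operator $x:=D_{i-1}^*D_{i-1}$ is a product of $O(\log N_i)$ projections attached to squares inside $\Lambda_{\lceil0.6N_i\rceil}$.
By \ref{P2}, it lies within $O(N_i^{-\infty})$ of $\fA(\Lambda_{\lceil0.9N_i\rceil})$.
Since $\omega(x)=0$, \ref{P3} gives
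\[
\|D_i\|^2=\|P_ixP_i\|=O(N_i^{-\infty}).
\]
The identity $D_i=D_iQ_{i+1}+D_{i+1}$ then yields $Q_ZP_{j+2}=\sum_{i\geq j+2}D_iQ_{i+1}$, and the bound follows.
\end{proof}

\begin{thm}\label{thm:Main}
Let $\omega$ be entropically clustering and let $(P_Y)$ be an asymptotic net for $\omega$.
For all large $N$, the Hamiltonian $\sum_vQ_{\Lambda_N+v}$ has $\omega$ as its only zero energy state, and it has gap at least $(1-O(N^{-1/16}))N^2$.
\end{thm}
\begin{proof}
Take $N_0=N$.
For a vector $\psi$ in a representation of $\fA$, define a function on $\bbZ^2$ by
\[
q_j(v):=\|Q_{\Lambda_{N_j}+v}\psi\|.
\]
Apply Corollary~\ref{cor:Four} at scale $N_j$ to the vector $\psi':=Q_{j+2}\psi$, and take square roots:
\[
\|Q_{j+1}\psi'\|\leq\Big(\sum_{k=1}^4\|Q_{Z_k}\psi'\|^2\Big)^{1/2}+CN_j^{-1/16}\|Q_{j+2}\psi\|.
\]
For each of the five squares $Z$ involved, $Q_Z\psi-Q_Z\psi'=Q_ZP_{j+2}\psi$ is bounded by Lemma~\ref{lem:Tails}.
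Write $Z_k=\Lambda_{N_j}+w_k$.
By translation invariance, every $v$ satisfies
\begin{equation}\label{eq:Recursion}
q_{j+1}(v)\leq\Big(\sum_{k=1}^4q_j(v+w_k)^2\Big)^{1/2}+CN_j^{-1/16}q_{j+2}(v)+C\sum_{i\geq j+3}N_i^{-2}q_i(v).
\end{equation}

Let $\|\cdot\|_*$ be either the $\ell^2$ norm or the $\ell^\infty$ norm on $\bbZ^2$, and put
\[
E_j:=\|q_j\|_*/N_j,\qquad E:=\sup_jE_j.
\]
In both norms, the first term on the right of \eqref{eq:Recursion} has norm at most $2\|q_j\|_*$.
As $2N_j/N_{j+1}=1+O(N_j^{-1/4})$, we obtain $E_{j+1}\leq E_j+CN_j^{-1/16}E$.
Summing over $j$ shows that
\begin{equation}\label{eq:Bootstrap}
E_0\geq(1-CN^{-1/16})E\qquad\text{whenever }E<\infty.
\end{equation}

\smallskip\noindent\underline{Uniqueness.}
Let $\psi$ be the GNS vector of a zero energy state $\sigma$, and use the $\ell^\infty$ norm.
Then $E\leq1$ and $E_0=0$, so $E=0$.
Thus $\sigma(P_j)=1$ for all $j$.
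By \ref{P3}, $\sigma(x)=\sigma(P_jxP_j)\to\omega(x)$ for every local $x$.

\smallskip\noindent\underline{Gap.}
Let $\psi=x\Omega$ with $x$ local, and use the $\ell^2$ norm.
By \ref{P1}, $q_j(v)=\|[Q_{\Lambda_{N_j}+v},x]\Omega\|$.
If $\Lambda_{N_j}+v$ has $\ell^\infty$ distance $r\geq1$ from the support of $x$, this is at most $2\|x\|f(r)$ by \ref{P2}.
Hence $\|q_j\|_2^2=O(N_j^2)$, with a constant depending on $x$, and $E<\infty$.

As $j\to\infty$, there are $(1-o(1))N_j^2$ values of $v$ for which \ref{P3} applies to $x$ and $Y=\Lambda_{N_j}+v$.
For these, uniformly,
\[
P_Yx\Omega=P_YxP_Y\Omega=\omega(x)\Omega+o(1),\qquad\text{so}\qquad q_j(v)^2=\Var(x)+o(1).
\]
Therefore $E^2\geq\Var(x)$, and \eqref{eq:Bootstrap} gives
\[
\sum_v\omega(x^*Q_{\Lambda_N+v}x)=N^2E_0^2\geq(1-CN^{-1/16})^2N^2\Var(x).
\qedhere
\]
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
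By Example~\ref{ex:LTO1}, the net $(p_Y)$ satisfies complete LTQO for its canonical state.
This state is entropically clustering by Lemma~\ref{lem:LTQOClusters}, and $(p_Y)$ is an asymptotic net for it.
Now apply Theorem~\ref{thm:Main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Remark~\ref{rem:Pure} and Proposition~\ref{prop:NetExists}, $\omega$ is entropically clustering and has an asymptotic net.
Theorem~\ref{thm:Main} supplies the Hamiltonian, and \ref{P2} bounds the tails of its terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $p_Y$ be the local ground state projections of $H=\sum_vh_v$.
By LTQO, they form an asymptotic net for the zero energy state $\omega$, and this state is unique, hence pure.
It is entropically clustering by Lemma~\ref{lem:LTQOClusters} under the first hypothesis, and by Remark~\ref{rem:Pure} under the second.

Let $H_N$ be the sum of the terms supported in $\Lambda_N$, and let $\lambda_N>0$ be its smallest non-zero eigenvalue.
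Then $H_N\geq\lambda_N(1-p_{\Lambda_N})$, and each $h_v$ occurs in at most $N^2$ translates of $H_N$.
For any one sufficiently large $N$, Theorem~\ref{thm:Main} gives
\[
\sum_v\omega(x^*h_vx)\geq\frac{\lambda_N}{N^2}\sum_v\omega\big(x^*(1-p_{\Lambda_N+v})x\big)\geq\frac{\lambda_N}{2}\Var(x)
\]
for all local $x$.
\end{proof}

\begin{rem}
In the second statement of Theorem~\ref{thm:C}, LTQO is needed only for squares.
Definition~\ref{defn:AsymptoticNet} imposes no relation between different rectangles, so the projections for the other shapes can be taken from Proposition~\ref{prop:NetExists}.
\end{rem}

\section{Examples}\label{sec:Examples}

Our first example gives non-commuting projections with complete LTQO, and it makes the comparison with \cite{MOS94} concrete.

\begin{ex}[Markov random fields]\label{ex:Markov}
Let $\mu$ be a translation invariant nearest neighbor Markov random field on $\{1,\dots,d\}^{\bbZ^2}$, possibly with hard constraints.
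For a configuration $\eta$ of positive probability on the outermost layer of a rectangle $Y$, let $\mu^\eta$ be the conditional law on the interior of $Y$.
Define
\[
\Phi_\eta:=|\eta\rangle\otimes\sum_\zeta\mu^\eta(\zeta)^{1/2}|\zeta\rangle,\qquad
p_Y:=\sum_\eta|\Phi_\eta\rangle\langle\Phi_\eta|.
\]
Assume weak mixing: for $Y=X^{+t}$, the restrictions of $\mu^\eta$ and $\mu$ to $X$ are within $C|X|e^{-t/\xi}$ in total variation, for all $\eta$.

By the Markov property, the marginal of $\Phi_\eta$ on $X$ is a mixture of pure states labeled by the configuration on $X^{+1}\setminus X$, and only the weights depend on $\eta$.
So these marginals converge to those of a state $\omega$ with $\omega(p_Y)=1$.
For $x\in\fA(X)$ and $t\geq1$, the operator $p_Yxp_Y$ is diagonal in the vectors $\Phi_\eta$.
Thus $\Theta_{X,t}$ has commutative range, its norm equals its completely bounded norm, and complete LTQO holds.
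For diagonal observables $x$, Theorem~\ref{thm:Main} becomes the Poincar\'e inequality for the heat bath dynamics of $\mu$ with large square blocks.
\end{ex}

The second example shows that Theorem~\ref{thm:A} depends on the tensor product structure of a spin system.

\begin{ex}[A gapless abstract net]\label{ex:Gapless}
For a rectangle $\Lambda$, let $K_\Lambda\subset\ell^2(\Lambda)$ be the space of functions with sum zero, and let $\fA(\Lambda)$ be the even part of the CAR algebra over $K_\Lambda$.
Disjoint rectangles give orthogonal spaces, so this is a translation invariant local net of finite dimensional algebras.
Let $p_\Lambda\in\fA(\Lambda)$ be the projection onto the vacuum of the modes in $K_\Lambda$.
It is minimal, so $p_\Delta\fA(\Lambda)p_\Delta=\bbC p_\Delta$ for all $\Lambda\subset\Delta$.
Hence all four axioms of \cite{JNPW} hold, with trivial boundary algebras, and the canonical state $\omega$ is the Fock vacuum.

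Fix $n$, and let $h_v\in\fA(\Lambda_n+v)$ be any uniformly bounded self-adjoint terms.
Take a non-zero smooth odd function with compact support in the plane, dilate it by $L$, restrict it to $\bbZ^2$, and normalize.
Call the result $g_1$, and let $g_2$ be a translate with disjoint support.
Both have sum zero, so $x:=a^*(g_1)a^*(g_2)$ is local, with $\Var(x)=1$ and $x^*x\Omega=\Omega$.

The vector $\psi:=x\Omega$ has a definite particle number, so $\langle\psi,p_\Lambda h(1-p_\Lambda)\psi\rangle=0$ for $h\in\fA(\Lambda)$.
Writing $e_v$ for the projection onto $K_{\Lambda_n+v}$, we obtain
\[
|\omega(x^*[h_v,x])|=|\langle\psi,h_v\psi\rangle-\omega(h_v)|\leq2\|h_v\|\big(\|e_vg_1\|^2+\|e_vg_2\|^2\big).
\]
The right side is $O(L^{-4})$, because the increments of $g_1$ and $g_2$ are $O(L^{-2})$.
It vanishes for all but $O(L^2)$ sites $v$.
So $\psi$ is a unit vector orthogonal to $\Omega$ with energy $O(L^{-2})$, and $\omega$ is not a gapped ground state of any bounded finite range interaction in this net.
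\end{ex}

\end{document}
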